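\documentclass{amsart}
\usepackage{amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Frob}{\mathrm{Fr}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\length}{length}

\title[Punctured spectra with rational covers]
{Finiteness of fundamental groups of punctured spectra whose covers have rational singularities}
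\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14B05; Secondary: 14F35, 14J17, 20E18}
\keywords{Local fundamental groups; rational singularities; fixed points}

\begin{document}

\begin{abstract}
Xu proved, using the minimal model program, that klt singularities have finite local \'etale fundamental groups. We prove finiteness for every normal singularity of characteristic zero whose quasi-\'etale covers all have rational singularities. Nothing is assumed about the canonical divisor. We also show that a smooth quasi-projective complex variety with infinite \'etale fundamental group has a finite \'etale cover with a non-zero logarithmic form of positive degree. Both results follow from a theorem, valid in any characteristic, on Euler characteristics of coherent sheaves in infinite towers of covers of order prime to the residue characteristic. The proof uses fixed points of abelian groups, the structure of profinite groups of finite rank and the negativity of exceptional divisors.
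\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

Let $A$ be an excellent henselian (for example, complete) normal local domain with algebraically closed residue field. Let $X \subset \Spec A$ be an open subscheme whose complement has codimension $\ge 2$, such as the punctured spectrum or the regular locus. For a finite quotient $G$ of the \'etale fundamental group $\pi_{1}(X)$, let $A_{G}$ be the normalization of $A$ in the corresponding Galois cover of $X$.

Following Mumford's work on surfaces \cite{Mum61}, Grothendieck asked for finiteness properties of the fundamental group of a punctured spectrum, and for its relation to the exceptional divisor of a resolution \cite[Expos\'e XIII, 3.1 and 3.2]{Gro05}. Grothendieck--Murre \cite{GM71} and Suzuki \cite{Suz22} prove finite generation results in this direction. We consider finiteness itself:

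\begin{Que}
Which properties of the singularities $A_{G}$ force $\pi_{1}(X)$ to be finite?
\end{Que}

For klt singularities in characteristic zero, finiteness is a theorem of Xu \cite{Xu14}. See \cite{TX17, Sti17} for the regular locus and Braun \cite{Bra21} for the topological fundamental group. It was proved for strongly $F$-regular singularities by Carvajal-Rojas--Schwede--Tucker \cite{CRST18}, and for BCM-regular ones by Cai--Lee--Ma--Schwede--Tucker \cite{CLMST}. Bhatt--Gabber--Olsson \cite{BGO17} recover Xu's theorem by reduction modulo $p$. These proofs use positivity of the anticanonical class, through a log Fano exceptional divisor or a positive volume-like invariant. The weaker, cohomological condition that $A$ has rational singularities does not suffice: among rational surface singularities, only the quotient singularities have finite local fundamental group \cite{Bri68}.

In this paper, we prove that rationality does suffice when it is imposed on all the covers:

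\begin{Thm} \label{thm:local}
Let $A$ and $X$ be as above, with residue field of characteristic zero. Let $\Gamma$ be a profinite quotient of $\pi_{1}(X)$, for example $\pi_{1}(X)$ itself. If $A_{G}$ has rational singularities for every finite quotient $G$ of $\Gamma$, then $\Gamma$ is finite.
\end{Thm}

In other words, every infinite Galois tower of quasi-\'etale covers of a normal singularity contains a non-rational singularity. The dimension is arbitrary, and the singularity need not be isolated, $\Q$-Gorenstein or log canonical. Here are some applications.

\begin{Cor} \label{cor:app}
Let $V$ be a normal complex variety, $v \in V$ a closed point and $X$ the regular locus of the spectrum of the henselization $\Order_{V, v}^{h}$.
\begin{enumerate}
\item \label{app:klt}
(Xu's theorem.) If $(V, \Delta)$ is klt for some $\Delta \ge 0$, then $\pi_{1}(X)$ is finite.
\item \label{app:splinter}
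If the reduction of $\Order_{V, v}$ is a splinter at a Zariski dense set of closed points of the base of an arithmetic model, then $\pi_{1}(X)$ is finite.
\item \label{app:gkp}
If every finite quasi-\'etale cover of $V$ has rational singularities, then $V$ has a finite Galois quasi-\'etale cover $W$ such that every finite \'etale cover of $W_{\reg}$ extends to a finite \'etale cover of $W$.
\end{enumerate}
\end{Cor}

Recall that a noetherian domain is a splinter if it is a direct summand of every finite extension. Statement \eqref{app:klt} is known. The proof here uses neither the minimal model program nor the $F$-signature. Statement \eqref{app:gkp} was proved for klt varieties by Greb--Kebekus--Peternell \cite{GKP16}.

The same method gives global results:

\begin{Thm} \label{thm:global}
Let $X$ be a smooth connected quasi-projective complex variety with infinite \'etale fundamental group.
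\begin{enumerate}
\item \label{gl:log}
Some connected finite \'etale cover of $X$ has a non-zero differential form of positive degree with logarithmic poles at infinity.
\item \label{gl:hol}
Assume that $X$ is the complement of a closed subset of codimension $\ge 2$ in a normal projective variety. Then a smooth compactification of some connected finite \'etale cover of $X$ has a non-zero holomorphic form of positive degree.
\end{enumerate}
\end{Thm}

For projective $X$, this follows at once from the multiplicativity of $\chi(\Order)$ in \'etale covers. For open $X$, multiplicativity fails, and the ramification along the boundary may be unbounded in the tower. Theorem \ref{thm:global} is related to the \'etale version of Campana's conjecture \cite[Conjecture 13.1]{Cam16}.

Both theorems are deduced from Theorem \ref{thm:main} below, which holds in any characteristic, including mixed characteristic, for towers of order prime to the residue characteristic over a given log resolution. It says that the greatest common divisor of the Euler characteristics of equivariant coherent sheaves on the exceptional fiber is unbounded in an infinite tower. For a rational singularity in characteristic zero, this number is $1$.

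The strategy is as follows. The stabilizers of points in the tower come from finitely many abelian subgroups of $\Gamma$, up to conjugacy. If the above Euler characteristics stay bounded, then every abelian group of prime power order acting on a member of the tower has an orbit of bounded length. This bounds the ranks of the Sylow subgroups of $\Gamma$. The theory of $\ell$-adic analytic groups then produces an open subgroup with infinite abelianization. Finally, infinite abelian towers are excluded by the negativity of exceptional divisors, as in \cite{Mum61}.

The statement on orbits is a variant, for singular schemes, of results of Haution \cite{Hau19} and Koll\'ar--Zhuang \cite{KZ24}. These were applied to ranks of groups acting on rationally connected varieties in \cite{XuJ19, KZ24}. The use of Euler characteristics as an index comes from \cite{ELW15}. The first part of the group theory follows the study of groups of finite rank by Lubotzky--Mann \cite{LM89}.

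Our results have three limitations. They say nothing about wild covers. In positive characteristic, we do not know whether the Euler characteristics in Theorem \ref{thm:main} are bounded for splinters, so finiteness for splinters themselves is not proved here. Lastly, Theorem \ref{thm:local} concerns only the \'etale fundamental group. Its topological analogue fails: by \cite{Kol13}, the link of a rational singularity can have as fundamental group any finitely presented group with trivial $H_{1}$ and $H_{2}$, such as Higman's infinite group without non-trivial finite quotients.

Section \ref{sec:prelim} states the general theorem and describes the stabilizers. Section \ref{sec:orbits} treats orbits of abelian groups and Section \ref{sec:groups} contains the group theory. Section \ref{sec:abelian} treats abelian towers and finishes the proof of the general theorem. The results above are deduced in Section \ref{sec:rational}.

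\begin{Notation}
In Sections \ref{sec:prelim}--\ref{sec:abelian}, let $A$ be any excellent henselian local domain with algebraically closed residue field $F$. We allow $A = F$. Let $p$ be the characteristic of $F$ if this is positive, and set $p = 1$ in characteristic zero.

Let $\fX$ be a connected regular scheme, projective over $A$, of dimension $d$. Let $D \subset \fX$ be a strict normal crossing divisor and set $X = \fX \setminus D$. Let $Y$ be the reduced closed fiber of $\fX$ and set $n = \dim Y$.

Let $\Gamma$ be a profinite quotient of $\pi_{1}(X)$ whose finite quotients have order prime to $p$. For a finite quotient $G$ of $\Gamma$, let $X_{G} \to X$ be the corresponding connected Galois cover, $\fX_{G}$ the normalization of $\fX$ in $X_{G}$, and $Y_{G}$ the reduced closed fiber of $\fX_{G}$. Thus $Y_{G}$ is a projective $F$-scheme of dimension $n$ with an action of $G$.

Subgroups and quotients of profinite groups, and generation, are understood in the topological sense. The letter $\ell$ denotes a prime number.
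\end{Notation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
\label{sec:prelim}

For a finite quotient $G$ of $\Gamma$, define
\[
\ind(G) = \gcd \bigl\{ \chi(Y_{G}, \cF) \bigm| \cF \text{ a $G$-equivariant coherent sheaf on } Y_{G} \bigr\}.
\]
This is a positive integer, since the structure sheaf of an orbit of closed points is such a sheaf. We say that $D$ is \emph{exceptional} if there is a birational $A$-morphism $\fX \to V$ to a normal projective $A$-scheme $V$ such that the image of $D$ has codimension $\ge 2$.

\begin{Thm} \label{thm:main}
Assume that $\ind(G)$ is bounded as $G$ runs through the finite quotients of $\Gamma$.
\begin{enumerate}
\item \label{main:ab}
If every open subgroup of $\Gamma$ has finite abelianization, then $\Gamma$ is finite.
\item \label{main:exc}
If $D$ is exceptional, then $\Gamma$ is finite.
\end{enumerate}
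\end{Thm}

We need the local structure of $\fX_{G}$. Set $m = |G|$, which is invertible on $\fX$. Let $x \in \fX$ be any point and let $t_{1}, \dots, t_{r}$ be local equations of the components of $D$ through $x$. By Abhyankar's lemma \cite[Theorem 2.3.2]{GM71}, there is an \'etale neighborhood $\Spec R$ of $x$ over which $\fX_{G}$ is a disjoint union of copies of
\begin{equation} \label{eq:kummer}
\bigl( \Spec R[t_{1}^{1/m}, \dots, t_{r}^{1/m}] \bigr) \big/ H
\end{equation}
for some subgroup $H \subset \mu_{m}^{r}$. The group $G$ permutes the copies transitively, and the stabilizer of a copy is its Galois group $\mu_{m}^{r} / H$.

\begin{Prop} \label{prop:inertia}
There exist abelian subgroups $I_{1}, \dots, I_{s} \subset \Gamma$ with the following properties.
\begin{enumerate}
\item \label{in:gen}
Each $I_{j}$ is generated by at most $d$ procyclic groups, each of which is an inertia group at the generic point of a component of $D$.
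\item \label{in:stab}
For every finite quotient $G$ of $\Gamma$, the stabilizer of any closed point of $Y_{G}$ is conjugate to the image of some $I_{j}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Partition $\fX$ according to the set of components of $D$ passing through a point. Let $S_{1}, \dots, S_{s}$ be those connected components of the parts that meet $Y$. Choose a closed point $x_{j} \in S_{j} \cap Y$. Let $I_{j}$ be the image in $\Gamma$ of
$\pi_{1}(X \times_{\fX} \Spec \Order_{\fX, x_{j}}^{h})$,
for some choice of base points. The description \eqref{eq:kummer} shows that $I_{j}$ is abelian and satisfies \eqref{in:gen}.

In \eqref{eq:kummer}, every point above the locus $t_{1} = \dots = t_{r} = 0$ has inertia group equal to the whole of $\mu_{m}^{r} / H$. Hence the conjugacy class in $G$ of the inertia groups above a point $x \in S_{j}$ is locally constant in $x$. As $S_{j}$ is connected, it is the class of the image of $I_{j}$. Since $F$ is algebraically closed, the inertia group of a closed point of $Y_{G}$ is its stabilizer. This proves \eqref{in:stab}.
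\end{proof}

\begin{Lem} \label{lem:cartier}
For every Weil divisor $\Delta$ on $\fX_{G}$, the divisor $|G|^{d} \Delta$ is Cartier.
\end{Lem}

\begin{proof}
We may check this over a strict henselization $R$ of $\fX$. The ring $R[t_{1}^{1/m}, \dots, t_{r}^{1/m}]$ is regular local, so the pullback of $\Delta$ to it is principal. Taking the norm, we see that $|H| \Delta$ is principal on \eqref{eq:kummer}. The order of $H$ divides $m^{d}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Orbits of abelian groups}
\label{sec:orbits}

Set
\[
c = \prod_{i = 1}^{n} (p^{i} - 1) \quad \text{if } p > 1,
\qquad
c = \bigl( (n + 1)! \bigr)^{2 n + 1} \quad \text{if } p = 1.
\]

\begin{Prop} \label{prop:orbit}
Let $B$ be a finite abelian group of order prime to $p$ acting on a non-empty projective $F$-scheme $Z$ of dimension $\le n$. Let $o(Z)$ be the greatest common divisor of the lengths of the orbits in $Z(F)$. Then $o(Z)$ divides $c \cdot \chi(Z, \cF)$ for every $B$-equivariant coherent sheaf $\cF$ on $Z$.
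\end{Prop}

Our schemes $Y_{G}$ are singular, so we use Frobenius in place of Todd classes. It plays the role of an Adams operation, as in \cite{GS87}.

\begin{proof}
First assume $p > 1$. Let $K$ be the Grothendieck group of $B$-equivariant coherent sheaves on $Z$, modulo the relations $[\cF \otimes \theta] = [\cF]$ for all characters $\theta \colon B \to F^{\times}$. Let $K_{i} \subset K$ be generated by the sheaves with support of dimension $\le i$. For such a sheaf $\cF$, we claim that
\begin{equation} \label{eq:cycle}
[\cF] \equiv \sum_{w} \length_{\Order_{Z, w}} (\cF_{w}) \, [\Order_{W}] \pmod{K_{i - 1}}.
\end{equation}
Here $w$ runs through representatives of the orbits of points with $i$-dimensional closure, and $W$ is the reduced closure of the orbit $B w$.

By d\'evissage, we may assume that $\cF$ is an $\Order_{W}$-module for one such $W$. Let $B_{w}$ be the stabilizer of $w$ and $B_{0}$ the kernel of its action on the residue field $\kappa(w)$. The $\kappa(w)$-vector space $\cF_{w}$ is the direct sum of its $B_{0}$-eigenspaces. These are stable under $B_{w}$, since $B$ is abelian and acts trivially on $F$. Take one of them and extend its character to a character $\theta$ of $B$. By Galois descent for the action of $B_{w} / B_{0}$ on $\kappa(w)$, this eigenspace has a basis on which $B_{w}$ acts by $\theta$. Hence, at the generic points of $W$, the sheaf $\cF$ is equivariantly isomorphic to a direct sum of sheaves of the form $\Order_{W} \otimes \theta$. Two equivariant $\Order_{W}$-modules that are generically isomorphic have the same class modulo $K_{i - 1}$: compare both with the intersection of their images in the sheaf of rational sections. This proves \eqref{eq:cycle}.

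The absolute Frobenius $\Frob \colon Z \to Z$ is finite and commutes with $B$. We have $\Frob_{\ast}(\cF \otimes \theta^{p}) \cong (\Frob_{\ast} \cF) \otimes \theta$, and every character of $B$ is a $p$-th power. Hence $\Frob_{\ast}$ acts on $K$ and preserves each $K_{i}$. It multiplies the length at $w$ by $[\kappa(w) : \kappa(w)^{p}] = p^{i}$. By \eqref{eq:cycle}, the operator $\Frob_{\ast} - p^{i}$ maps $K_{i}$ into $K_{i - 1}$. Therefore
\[
\prod_{i = 1}^{n} (\Frob_{\ast} - p^{i}) \, [\cF] \in K_{0}
\]
for every $\cF$. Since $F$ is perfect, $\Frob_{\ast}$ preserves $\chi$. So this class has Euler characteristic $\pm c \cdot \chi(Z, \cF)$. On $K_{0}$, the values of $\chi$ are divisible by $o(Z)$. This proves the case $p > 1$.

Now assume $p = 1$. Spread out $Z$, the action and $\cF$ over a finitely generated subring $R \subset F$ in which $|B|$ is invertible. After localizing $R$, we may assume that the fibers have dimension $\le n$ and that $\cF$ is flat over $R$. We may also assume that every subgroup of $B$ without fixed points on $Z$ has no fixed points on any geometric fiber $Z'$. Then each stabilizer on $Z'$ is contained in a stabilizer on $Z$, so $o(Z)$ divides $o(Z')$. Almost all primes $q$ occur as residue characteristics of $R$. By the first case, $o(Z)$ divides
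\[
\chi(Z, \cF) \prod_{i = 1}^{n} (q^{i} - 1)
\]
for almost all $q$.

Given $\ell$, use Dirichlet's theorem to choose such a $q$ that is a primitive root modulo $\ell^{2}$ if $\ell$ is odd, and congruent to $3$ modulo $8$ if $\ell = 2$. For $1 \le i \le n$, the valuation $v_{\ell}(q^{i} - 1)$ is then at most $2 + v_{\ell}(i)$, and it is zero if $\ell > n + 1$. So the above product has $\ell$-adic valuation at most $v_{\ell}(c)$, and the result follows.
\end{proof}

\begin{Prop} \label{prop:small}
Let $G$ be a finite quotient of $\Gamma$ and $B \subset G$ an abelian subgroup of prime power order. Then $B$ has a subgroup of index at most $c \cdot \ind(G)$ that is conjugate in $G$ to a subgroup of the image of some $I_{j}$.
\end{Prop}

\begin{proof}
The lengths of the $B$-orbits on $Y_{G}$ are powers of one prime, so their greatest common divisor is their minimum. It divides $c \cdot \ind(G)$ by Proposition \ref{prop:orbit}. Apply Proposition \ref{prop:inertia} \eqref{in:stab} to a point of a shortest orbit.
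\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Profinite groups}
\label{sec:groups}

Besides the odd order theorem \cite{FT63}, we use the following known facts.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
If $B$ is a finite abelian $\ell$-group generated by $a$ elements, then every $\ell$-subgroup of $\Aut(B)$ is generated by $a (5 a - 1) / 2$ elements \cite[Lemma 7.44]{Rob72}.
\item
(Tate.) Let $N$ be a normal subgroup of a finite group with Sylow $\ell$-subgroup $P$. If $N \cap P$ lies in the Frattini subgroup $\Phi(P)$, then $N$ has a normal $\ell$-complement \cite[IV.4.7]{Hup67}.
\item
(Zassenhaus.) The derived length of a solvable linear group of degree $\le r$ over any field is bounded by a number $\rho(r)$ \cite[Chapter 3]{Weh73}.
\item
Let $P$ be a pro-$\ell$ group of finite rank, that is, one whose closed subgroups need boundedly many generators. Then $P$ has an open characteristic uniform subgroup $U$. This $U$ is torsion-free and $\ell$-adic analytic, say of dimension $e$. Its closed subgroups have dimension $\le e$, and those of dimension $e$ are open. The subgroups $U_{k} = U^{\ell^{k}}$ are open and characteristic, and $U_{k} / U_{2 k} \cong (\Z / \ell^{k} \Z)^{e}$. See \cite[Chapters 2--4 and 8--9]{DDMS99}.
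\end{enumerate}

\begin{Prop} \label{prop:group}
Let $\Pi$ be a profinite group, $I_{1}, \dots, I_{s}$ abelian subgroups each generated by $d$ elements, and $C$ a positive integer. Assume the following.
\begin{enumerate}
\item \label{gr:small}
In every finite quotient of $\Pi$, every abelian subgroup of prime power order has a subgroup of index $\le C$ that is conjugate to a subgroup of the image of some $I_{j}$.
\item \label{gr:fab}
Every open subgroup of $\Pi$ has finite abelianization.
\end{enumerate}
Then $\Pi$ is finite.
\end{Prop}

\begin{proof}
We first bound the ranks of the Sylow subgroups. Let $G$ be a finite quotient of $\Pi$. By \eqref{gr:small}, every abelian $\ell$-subgroup of $G$ is generated by $a = d + \lfloor \log_{2} C \rfloor$ elements. Let $P \subset G$ be any $\ell$-subgroup and $B$ a maximal abelian normal subgroup of $P$. Then $B$ is its own centralizer in $P$, so $P / B$ embeds in $\Aut(B)$. By (a), the group $P$ is generated by
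\[
r = a + a (5 a - 1) / 2
\]
elements. This number is independent of $\ell$ and $G$. Hence every closed pro-$\ell$ subgroup of $\Pi$ is generated by $r$ elements.

Next we find an open normal pro-nilpotent subgroup. Let $P$ be a Sylow pro-$2$ subgroup of $\Pi$. It is finitely generated, so $\Phi(P)$ is open in $P$. Choose an open normal subgroup $\Pi_{1} \subset \Pi$ with $\Pi_{1} \cap P \subset \Phi(P)$. For any open normal subgroup $N$ of $\Pi$ contained in $\Pi_{1}$, fact (b) applied to $\Pi / N$ shows that $\Pi_{1} / N$ has a normal $2$-complement. So $\Pi_{1} / N$ is solvable by the odd order theorem. Its chief factors are elementary abelian of rank $\le r$. By (c), its $\rho(r)$-th derived subgroup centralizes all of them, and is therefore nilpotent. Thus the $\rho(r)$-th derived subgroup $\Pi_{2}$ of $\Pi_{1}$ is pro-nilpotent. It is normal in $\Pi$, and it is open by repeated use of \eqref{gr:fab}.

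Write $\Pi_{2} = \prod_{\ell} P_{\ell}$ as the product of its Sylow subgroups, which are normal in $\Pi$. By \eqref{gr:fab}, only finitely many $P_{\ell}$ are non-trivial. Suppose that $\Pi$ is infinite. Then some $P_{\ell}$ is infinite. Both assumptions pass to quotients of $\Pi$, so we may divide by the other factors and assume $\Pi_{2} = P_{\ell}$. By (d), the group $\Pi$ then has an open normal uniform pro-$\ell$ subgroup $U$ of dimension $e \ge 1$.

Choose $k$ with $\ell^{k} > C$. Apply \eqref{gr:small} to the normal abelian subgroup
\[
B = U_{k} / U_{2 k} \cong (\Z / \ell^{k} \Z)^{e}
\]
of $\Pi / U_{2 k}$. For some $j$, the image of $J = I_{j} \cap U_{k}$ has index less than $\ell^{k}$ in $B$. A subgroup of $B$ generated by $e - 1$ elements has index at least $\ell^{k}$. So $J$ needs at least $e$ generators. As $J$ is a finitely generated torsion-free abelian pro-$\ell$ group, it is isomorphic to $\Z_{\ell}^{e'}$ with $e' \ge e$. By (d), it is open in $U$. Hence $J$ is an infinite abelian open subgroup of $\Pi$, contradicting \eqref{gr:fab}.
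\end{proof}

By Propositions \ref{prop:inertia} and \ref{prop:small}, the group $\Gamma$ satisfies \eqref{gr:small} when $\ind(G)$ is bounded. This proves Theorem \ref{thm:main} \eqref{main:ab}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Abelian towers}
\label{sec:abelian}

In this section, assume that $D$ is exceptional for a morphism $\fX \to V$.

\begin{Prop} \label{prop:finiteinertia}
If $\Gamma$ has an open normal abelian subgroup $\Gamma'$, then the groups $I_{1}, \dots, I_{s}$ are finite.
\end{Prop}

\begin{proof}
Set $G = \Gamma / \Gamma'$ and $N = |G|^{d}$. Let $D_{1}, \dots, D_{t}$ be the prime divisors of $\fX_{G}$ above $D$. By Lemma \ref{lem:cartier}, any Weil divisor $\Delta$ on $\fX_{G}$ and any integral projective curve $Z \subset Y_{G}$ have an intersection number $\Delta \cdot Z \in N^{-1} \Z$.

We claim that the functions $Z \mapsto D_{i} \cdot Z$ are linearly independent over $\Q$. Let $M = \sum_{i} b_{i} D_{i}$ be a Cartier divisor with $M \cdot Z = 0$ for all $Z$. If $L$ is an ample divisor on $\fX_{G}$, then $L + k M$ is ample on $Y_{G}$, and hence on $\fX_{G}$, for all $k \in \Z$. So $M$ is numerically trivial on every fiber over $\Spec A$. Let $V_{G}$ be the normalization of $V$ in the function field of $\fX_{G}$. The divisor $M$ is exceptional and relatively numerically trivial for the projective birational morphism $\fX_{G} \to V_{G}$ of normal excellent schemes. The negativity lemma says that an exceptional $\Q$-Cartier divisor whose negative is relatively nef is effective; see \cite[Lemma 3.39]{KM98}, and \cite[Section 2]{BMP23} for excellent schemes. Applying it to $M$ and $-M$, we get $M = 0$. This proves the claim.

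Choose curves $Z_{1}, \dots, Z_{t}$ for which the matrix $(D_{i} \cdot Z_{j})$ is invertible. Inverting it, we find a positive integer $N'$ such that, for all $b_{1}, \dots, b_{t} \in \Q$,
\begin{equation} \label{eq:denom}
\Bigl( \sum_{i} b_{i} D_{i} \Bigr) \cdot Z_{j} \in N^{-1} \Z \text{ for all } j
\quad \Longrightarrow \quad
N' b_{i} \in \Z \text{ for all } i.
\end{equation}

Let $\theta$ be a character of $\Gamma'$ of order $m$. Since $m$ is prime to $p$, the ring $A$ contains the $m$-th roots of unity. By Kummer theory, the cyclic cover of $X_{G}$ defined by $\theta$ is obtained by extracting an $m$-th root of a rational function $f$. This cover is \'etale over $X_{G}$, so on $\fX_{G}$ we have
\[
\operatorname{div}(f) = m \Delta + \sum_{i} a_{i} D_{i}
\]
for a Weil divisor $\Delta$ and integers $a_{i}$. A principal divisor has degree zero on each $Z_{j}$. Hence \eqref{eq:denom} applies to $b_{i} = a_{i} / m$. The denominator of $a_{i} / m$ is the ramification index of the cover along $D_{i}$, which is the order of $\theta$ on the inertia group of $D_{i}$ in $\Gamma'$. So this order divides $N'$.

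Since $N'$ does not depend on $\theta$, the procyclic inertia group of each $D_{i}$ in $\Gamma'$ is finite. Hence the inertia groups of the components of $D$ in $\Gamma$ are finite. We conclude by Proposition \ref{prop:inertia} \eqref{in:gen}.
\end{proof}

\begin{Prop} \label{prop:fab}
If $\ind(G)$ is bounded, then every open subgroup of $\Gamma$ has finite abelianization.
\end{Prop}

\begin{proof}
It is enough to treat an open normal subgroup $\Gamma'$. Dividing $\Gamma$ by the commutator subgroup of $\Gamma'$, we may assume that $\Gamma'$ is abelian. By Proposition \ref{prop:finiteinertia}, the orders of $I_{1}, \dots, I_{s}$ divide some positive integer $h$.

Let $G$ be any finite quotient of $\Gamma$ and $B$ the image of $\Gamma'$ in $G$. By Proposition \ref{prop:inertia} \eqref{in:stab}, every $B$-orbit in $Y_{G}(F)$ has length divisible by $|B| / \gcd(|B|, h)$. By Proposition \ref{prop:orbit}, the order of $B$ divides $h \, c \cdot \ind(G)$. This is bounded, so $\Gamma'$ is finite.
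\end{proof}

Together with Theorem \ref{thm:main} \eqref{main:ab}, this proves Theorem \ref{thm:main} \eqref{main:exc}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Characteristic zero case}
\label{sec:rational}

For the rest of the paper, $F$ has characteristic zero. We use resolution of singularities and principalization for excellent $\Q$-schemes \cite{Tem12, Tem18}. These are functorial, and so they are equivariant for finite group actions.

The following is well known; see \cite[Lemma 1.2]{Nam01}. We recall the proof for our class of rings.

\begin{Prop} \label{prop:acyclic}
Let $A'$ be an excellent normal local domain with residue field $F$ and with rational singularities. Let $\fX' \to \Spec A'$ be a projective resolution whose reduced closed fiber $Y'$ is a normal crossing divisor. Then $\chi(Y', \Order_{Y'}) = 1$.
\end{Prop}

\begin{proof}
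The scheme $Y'$ is connected by Zariski's main theorem, so $H^{0}(Y', \Order) = F$. Let $Y'_{k}$ be the $k$-th infinitesimal neighborhood of $Y'$. A coefficient field of the completion of $A'$ makes it a projective $F$-scheme. We claim that
\begin{equation} \label{eq:surj}
H^{q}(Y'_{k}, \Order) \to H^{q}(Y', \Order)
\end{equation}
is surjective. By the Lefschetz principle, we may assume $F = \C$. Since $Y'$ has normal crossings, the map $H^{q}(Y'(\C), \C) \to H^{q}(Y', \Order)$ is surjective by Hodge theory \cite{DB81}. It factors through \eqref{eq:surj}, which proves the claim.

The groups in \eqref{eq:surj} have finite length, so surjectivity persists in the inverse limit over $k$. By the theorem on formal functions, the limit of the left-hand side is the completion of $H^{q}(\fX', \Order)$. This is zero for $q \ge 1$. Hence $H^{q}(Y', \Order) = 0$ for $q \ge 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
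If $\dim A \le 1$, then $X = \Spec A$ is simply connected. So assume $\dim A \ge 2$. Let $X^{\circ}$ be obtained from $X$ by removing the singular locus and the closed point of $\Spec A$. By normality, $\pi_{1}(X^{\circ})$ surjects onto $\pi_{1}(X)$. So we may assume $X = X^{\circ}$.

Take a projective resolution $\fX \to \Spec A$ that is an isomorphism over $X$ and for which $D = \fX \setminus X$ is a strict normal crossing divisor. Then $D$ is exceptional, with $V = \Spec A$.

For a finite quotient $G$ of $\Gamma$, take a $G$-equivariant projective resolution $\fX' \to \fX_{G}$ whose reduced closed fiber $Y'$ is a normal crossing divisor. Let $g \colon Y' \to Y_{G}$ be the induced morphism. The sheaves $R^{q} g_{\ast} \Order_{Y'}$ are $G$-equivariant, so $\ind(G)$ divides
\begin{equation} \label{eq:leray}
\chi(Y', \Order_{Y'}) = \sum_{q} (-1)^{q} \chi(Y_{G}, R^{q} g_{\ast} \Order_{Y'}).
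\end{equation}
The ring $A_{G}$ is local with residue field $F$, since $A$ is henselian, and $\fX'$ is a resolution of $\Spec A_{G}$. By Proposition \ref{prop:acyclic}, we get $\ind(G) = 1$. Hence $\Gamma$ is finite by Theorem \ref{thm:main} \eqref{main:exc}.
\end{proof}

The proof shows more. If $\Gamma$ is infinite, then the numbers \eqref{eq:leray} either vanish for some $G$ or are unbounded. The first case occurs for cones over elliptic curves and the second for cones over curves of higher genus.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Take $A = F = \C$ and $\Gamma = \pi_{1}(X)$. Let $\fX$ be a smooth projective compactification of $X$ with strict normal crossing boundary $D$. In case \eqref{gl:hol}, choose it above the given normal variety, so that $D$ is exceptional.

Suppose that no smooth compactification of a connected finite \'etale cover has a non-zero holomorphic form of positive degree. By Hodge symmetry, an equivariant resolution $\fX'$ of $\fX_{G} = Y_{G}$ has $\chi(\fX', \Order) = 1$. As in \eqref{eq:leray}, we get $\ind(G) = 1$ for all $G$.

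In case \eqref{gl:hol}, this contradicts Theorem \ref{thm:main} \eqref{main:exc}. In case \eqref{gl:log}, Theorem \ref{thm:main} \eqref{main:ab} gives a connected finite \'etale cover $X'$ whose fundamental group has infinite abelianization. Thus $H^{1}(X'(\C), \C) \ne 0$. For a normal crossing compactification $(\fX', D')$ of $X'$, the dimension of this space is
\[
h^{0}(\fX', \Omega^{1}(\log D')) + h^{1}(\fX', \Order).
\]
The second term is zero by assumption. So $X'$ has a non-zero logarithmic one-form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:app}]
For \eqref{app:klt} and \eqref{app:splinter}, set $A = \Order_{V, v}^{h}$ and let $G$ be a finite quotient of $\pi_{1}(X)$. There are an affine \'etale neighborhood $(V', v')$ of $v$ and a finite quasi-\'etale $G$-cover $W \to V'$ of normal varieties, with a unique point $w$ above $v'$, such that $A_{G} = \Order_{W, w}^{h}$. By Theorem \ref{thm:local}, it is enough to show that $W$ has rational singularities at $w$.

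\eqref{app:klt}
With the pullback of $\Delta$, the variety $W$ is klt \cite[Proposition 5.20]{KM98}. So it has rational singularities \cite[Theorem 5.22]{KM98}.

\eqref{app:splinter}
Enlarge and localize the base of the model so that $V'$, $W$ and the properties above spread out. The closed points above the given dense set are still dense. At such a point, let $R \subset R'$ be the reductions of $\Order_{V', v'} \subset \Order_{W, w}$. The ring $R$ is a splinter, since this property ascends along essentially \'etale maps \cite{DT19}.

We show that $R'$ is a splinter. As $R \subset R'$ is a finite quasi-\'etale extension of normal domains, the trace freely generates the $R'$-module $\Hom_{R}(R', R)$. Being a sum of automorphisms of the local ring $R'$, the trace sends non-units to non-units. Let $R' \subset R''$ be a finite extension and $\psi \colon R'' \to R$ an $R$-linear map with $\psi(1) = 1$. By adjunction, $\psi = \Tr \circ \psi'$ for an $R'$-linear map $\psi' \colon R'' \to R'$. Then $\psi'(1)$ is a unit, so $R' \subset R''$ splits.

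By Smith \cite{Smi94}, the tight closure of a parameter ideal of an excellent local domain equals its plus closure. So $R'$ is $F$-rational. This holds at a dense set of closed points of the base, and hence $W$ has rational singularities at $w$ by \cite[Theorem 3.1 and the proof of Theorem 4.3]{Smi97}.

\eqref{app:gkp}
Let $A$ be the strict henselization of $V$ at any geometric point. Let $\Gamma$ be the image in $\pi_{1}(V_{\reg})$ of the fundamental group of the regular locus of $\Spec A$. Every open subgroup of $\Gamma$ is the intersection of $\Gamma$ with an open subgroup of $\pi_{1}(V_{\reg})$. So each $A_{G}$ is a strict henselization of a finite quasi-\'etale cover of $V$, and it has rational singularities. By Theorem \ref{thm:local}, the group $\Gamma$ is finite. By Stibitz \cite[Theorem 1]{Sti17}, the finiteness of all these images is equivalent to the existence of $W$.
\end{proof}

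\end{document}
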